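\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Emb}{Emb}
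\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Topological symplectic manifolds and the four-sphere]{Odd Sphere Bundles, Topological Symplectic Manifolds, and the Four-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A topological symplectic manifold is a manifold with an atlas whose transition maps are locally uniform limits of symplectic embeddings. We prove that the four-sphere has no such atlas. More generally, if a closed topological symplectic four-manifold has no second cohomology mod $3$, then its Euler characteristic is divisible by $3$. The proof probes the tangent sphere bundle with neighborhoods of immersed Lagrangian spheres. We also show that a closed topological symplectic manifold of any dimension $2n\ge4$ has a canonical symplectic cohomology class. It follows that the odd sphere bundles of Tanaka--Tseng and the $A_\infty$-algebras of Tsai--Tseng--Yau are invariant under symplectic homeomorphisms.
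\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Tanaka and Tseng~\cite{TT} gave a topological description of the $A_\infty$-algebras $\cF_p$ that Tsai--Tseng--Yau~\cite{TTY} attach to a symplectic manifold $(M^{2n},\omega)$. The algebra $\cF_p$ is equivalent to $\cone(\omega^{p+1})$, so it depends only on the class $[\omega]$. When this class is integral, $\cF_p$ is a model for the sphere bundle $S^{2p+1}\to E_p\to M$ with Euler class $[\omega]^{p+1}$. This led them to ask how much symplectic geometry can be read from the topology of odd sphere bundles.

The question is most pressing when there are no differential forms to begin with. By the theorem of Eliashberg and Gromov~\cite{El,Gr}, a diffeomorphism which is a uniform limit of symplectomorphisms is symplectic. One therefore calls a homeomorphism \emph{symplectic} if it is locally a uniform limit of symplectic embeddings. A \emph{topological symplectic manifold}, or $C^0$-symplectic manifold, is a manifold with an atlas whose transition maps are symplectic homeomorphisms. Two questions arise at once:
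\begin{itemize}
\item[(1)] Does such an atlas constrain the homotopy type of an oriented manifold? In particular, does $S^4$ have one?
\item[(2)] Do the class $[\omega]$, the bundles $E_p$ and the algebras $\cF_p$ survive in this setting?
\end{itemize}

The question about spheres is usually attributed to Hofer, and is one of the basic problems of $C^0$ symplectic topology. A smooth symplectic form on $S^4$ is excluded by Stokes's theorem. That argument extends to Lipschitz atlases, as Joksimovi\'c observed, but it has no meaning for continuous ones. Cristofaro-Gardiner and Zhang~\cite{CZ} associated a bi-Lipschitz structure to a topological symplectic structure, and so found topological four-manifolds that have none. Their obstruction vanishes for every smooth manifold. Our main result answers question (1).

\begin{theorem}\label{thm.main}
The sphere $S^4$ admits no topological symplectic structure. More generally, if $M$ is a closed connected topological symplectic four-manifold with $H^2(M;\FF_3)=0$, then
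\[
\chi(M)\equiv 0 \pmod 3 .
\]
\end{theorem}

The theorem also excludes every $\FF_3$-homology four-sphere, and the connected sum of $k$ copies of $S^1\times S^3$ for $k\not\equiv1\pmod 3$. No regularity is assumed of the transition maps, and their local approximations need not be compatible with one another.

As for question (2), the periods of $\omega$ cannot be transported by integrating over surfaces. Buhovsky and Opshtein~\cite{BO} constructed symplectic homeomorphisms that rescale the area of a smooth symplectic disk. Nevertheless, the answer is positive.

\begin{theorem}\label{thm.class}
Every closed topological symplectic manifold $M$ of dimension $2n\ge4$ has a canonical class $[\omega_M]\in H^2(M;\RR)$. It is preserved by symplectic homeomorphisms, and it is the class of the symplectic form when the structure is smooth.
\end{theorem}

\begin{corollary}\label{cor.TT}
Let $h:M\to M'$ be a symplectic homeomorphism of closed smooth symplectic manifolds of dimension at least four. Then $\cF_p(M)\simeq\cF_p(M')$ as $A_\infty$-algebras for every $p$. If one symplectic class is integral then so is the other, and for corresponding integral lifts, $h$ is covered by homeomorphisms $E_p(M)\to E_p(M')$.
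\end{corollary}

We do not know whether $[\omega_M]$ can vanish, so Theorem~\ref{thm.main} does not follow from Theorem~\ref{thm.class}. Its proof is independent, and concerns the Euler class of a different odd sphere bundle, the tangent $S^3$-bundle of $M$.

The idea is as follows. Call an immersed Weinstein neighborhood of a Lagrangian two-sphere a \emph{tube}, and order tubes by inclusion. Strict inclusion is stable under $C^0$-small perturbations. As a result, the homotopy type of the category of tubes in a small open set does not depend on the chart in which the tubes are smooth. In a fixed chart this homotopy type can be computed from one rigidity theorem, Hind's theorem on Lagrangian spheres in $T^*S^2$, and one flexibility theorem, the Gromov--Lees $h$-principle. In Section~\ref{section.tubes} we obtain in this way a fibration over $M$ with known fiber, and $H^4(M;\FF_3)$ injects into the cohomology of its total space when $H^2(M;\FF_3)=0$. In Section~\ref{section.euler} we show, using a Steenrod operation, that the Euler class mod $3$ vanishes on this total space.

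Several ideas have classical precedents. Novikov~\cite{No} proved the topological invariance of characteristic classes by using open subsets of a prescribed homotopy type. Borel and Serre~\cite{BS} used Steenrod operations to exclude almost complex structures on spheres. The recovery of a space from a category of open sets goes back to Segal~\cite{Se}. The proof of Theorem~\ref{thm.class}, in Section~\ref{section.class}, is a local form of the $C^0$-continuity of spectral invariants~\cite{Vi,BHS}, and it relies on Shelukhin's bound~\cite{Sh} for the spectral norm.

\section{Recollections}

Here we fix notation and state the results that we quote. We write $D_r\subset T^*S^n$ for the closed disk bundle of radius $r$ for the round metric, and $Z$ for the zero section. An immersion of $D_r$ is always the restriction of a local homeomorphism defined near $D_r$, and likewise for a symplectic immersion.

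\subsection{Topological symplectic manifolds}\label{section.atlas}

A homeomorphism between open subsets of $\RR^{2n}$ is \emph{symplectic} if every point has a neighborhood on which it is a uniform limit of smooth symplectic embeddings. Such maps preserve orientation and Lebesgue measure, and they are closed under composition and inversion. A homeomorphism of topological symplectic manifolds is symplectic if it is so in charts.

Let $M$ be a closed topological symplectic manifold. We fix a finite atlas $\phi_i:U_i\to\RR^{2n}$ such that each $\phi_i$ extends to a chart on a neighborhood of $\overline{U_i}$.

\begin{defn}
An open set $V\subset M$ is \emph{small} if it lies in some $U_i$ and, for all $i,j$, the map $\phi_i\phi_j^{-1}$ is a uniform limit of symplectic embeddings on $\phi_j(V\cap U_i\cap U_j)$.
\end{defn}

Every point has a small neighborhood, and open subsets of small sets are small. We will often lift maps through an immersion.

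\begin{lemma}\label{lemma.lift}
Let $f$ be a topological immersion of $D_r$ into a $2n$-manifold, and let $r''<r'<r$. Let $\gamma$ be a continuous injection, defined on $f(D_r)$ and sufficiently close to the identity. Then there is a unique map $\gamma^f:D_{r'}\to\inte D_r$ close to the inclusion with $f\gamma^f=\gamma f$. It is an embedding, it tends to the inclusion as $\gamma$ tends to the identity, and $\gamma^f(\inte D_{r'})\supset D_{r''}$.
\end{lemma}

\begin{proof}
By compactness, $f$ is injective on all balls of some fixed radius, and the local inverses of $f$ define $\gamma^f$. If $\gamma^f(v)=\gamma^f(w)$, then $v$ and $w$ are close, and $f(v)=f(w)$ because $\gamma$ is injective. Hence $v=w$. The last assertion holds by degree theory.
\end{proof}

\subsection{Lagrangian spheres}\label{section.lagrangian}

Spaces of smooth maps and submanifolds carry the $C^\infty$ topology.

\begin{theorem}[Hind~\cite{Hi}]\label{thm.hind}
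The space of embedded Lagrangian spheres in $T^*S^2$ is weakly contractible.
\end{theorem}

Rescaling the fibers shows that the same is true in $\inte D_r$. Let $\Emb(D_r)$ be the space of Lagrangian embeddings $S^2\to\inte D_r$ of degree $+1$ over the zero section. It is a principal $\mathrm{Diff}^+(S^2)$-bundle over the space of Lagrangian spheres. Since $\mathrm{Diff}^+(S^2)\simeq SO(3)$ by Smale's theorem~\cite{Sm}, the homotopy orbit space for the reparametrization action satisfies
\begin{equation}\label{eqn.hind}
\Emb(D_r)_{hSO(3)}\simeq *.
\end{equation}

For an open set $O\subset\RR^4$, let $\Imm(O)$ be the space of Lagrangian immersions $S^2\to O$. Let $\Mon$ be the space of fiberwise linear maps $TS^2\to\RR^4$ that send each fiber isomorphically to a Lagrangian plane. The parametric $h$-principle for Lagrangian immersions has the following special case.

\begin{theorem}[Gromov--Lees~\cite{Gr,Le,EM}]\label{thm.GL}
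If $O$ is contractible, the differential $\Imm(O)\to\Mon$ is a weak equivalence.
\end{theorem}

The rest of this subsection is used only in Section~\ref{section.class}. Let $n\ge2$, and write $\lambda$ for the standard primitive of the symplectic form on $\RR^{2n}$ or $T^*S^n$. An \emph{exact} symplectic map is a map $g$ together with a function $S$ such that $g^*\lambda-\lambda=dS$. Exact maps compose by $(g,S)(g',S')=(gg',S\circ g'+S')$. A \emph{brane} is an embedded Lagrangian sphere $K\subset T^*S^n$ together with a primitive of $\lambda|_K$. Exact embeddings carry branes to branes, by adding $S$ to the primitive. We give $Z$ the zero primitive.

Any two branes are isomorphic up to shift in the Fukaya category over $\FF_2$~\cite{FSS,Na}. Their Floer cohomology is thus a shift of $H^*(S^n;\FF_2)$, and the isomorphism is the unique nonzero class of lowest degree. Let $c(K,K')\in\RR$ be the spectral number of this class. With the appropriate order of the arguments, it has the following properties.
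\begin{enumerate}
\item[(S1)] $c(K,K)=0$. Adding constants $s,s'$ to the primitives of $K,K'$ adds $s-s'$ to $c(K,K')$.
\item[(S2)] $c(K,K'')\le c(K,K')+c(K',K'')$.
\item[(S3)] If $\psi:D_r\to T^*S^n$ is an exact symplectic embedding and $K,K'\subset\inte D_r$, then $c(\psi K,\psi K')=c(K,K')$.
\item[(S4)] There is a constant $C$ such that $c(K,Z)+c(Z,K)\le C\delta$ whenever $K\subset D_\delta$.
\end{enumerate}
The first two are the usual normalization and triangle inequality. The third holds because Floer strips do not leave a Liouville subdomain~\cite[Lemma 7.2]{AS}. The fourth is Viterbo's conjectured bound, proved for exact Lagrangians in $T^*S^n$ by Shelukhin~\cite{Sh}; see also~\cite{GV}.

\subsection{Homotopy colimits}

We write $|\cC|$ for the classifying space of a small category. We use three standard facts.
\begin{enumerate}
\item[(H1)] If every map in a diagram of spaces $Y$ indexed by $\cC$ is a weak equivalence, then the homotopy fibers of $\hocolim Y\to|\cC|$ are the spaces $Y(c)$~\cite{Qu}. For a diagram of pairs whose maps are cohomology isomorphisms, one still has the Serre spectral sequence and the Leray--Hirsch theorem.
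\item[(H2)] A homotopy colimit over a Grothendieck construction is an iterated homotopy colimit~\cite{Th}. In particular, a fibration or opfibration of categories with weakly contractible fibers is a weak equivalence.
\item[(H3)] Let $c\mapsto O_c$ be a functor from $\cC$ to the open subsets of a space $Y$. Suppose that for each $y\in Y$ the full subcategory $\{c:y\in O_c\}$ is weakly contractible. Then $\hocolim O_c\to Y$ is a weak equivalence~\cite[Theorem A.3.1]{Lu}.
\end{enumerate}
We need a variant of (H3).

\begin{lemma}\label{lemma.etale}
Let $E$ be a diagram of spaces over $Y$, indexed by $\cC$, such that each $E(c)\to Y$ is a local homeomorphism. For $y\in Y$ let $\cC_y$ be the category of pairs $(c,z)$ with $z\in E(c)$ lying over $y$. If every $\cC_y$ is weakly contractible, then $\hocolim E\to Y$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $\cO(c)$ be the poset of open subsets of $E(c)$ that map injectively to $Y$. Taking images makes this a functor of $c$; let $\cN$ be its Grothendieck construction. The members of $\cO(c)$ containing a given point form a nonempty family closed under intersection. So (H2) and (H3) give $\hocolim_{(c,O)\in\cN}O\simeq\hocolim E$. Now identify each $O$ with its image in $Y$. The subcategory of $\cN$ on which this image contains $y$ is opfibered over $\cC_y$ with weakly contractible fibers. A second application of (H3) gives $\hocolim_\cN O\simeq Y$.
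\end{proof}

\section{The symplectic class}\label{section.class}

In a smooth Darboux atlas, one finds $[\omega]$ by choosing primitives for the transition maps and measuring their failure to be a cocycle. In a topological atlas the approximating maps themselves fail to be a cocycle, by errors which are small only in the $C^0$ sense. We will attach an action to such an error.

\subsection{The action of an infinitesimal approximation}

Let $\cR$ be the vector space of real sequences modulo those tending to zero. It contains $\RR$ as the constant sequences.

\begin{defn}
An \emph{approximation} on an open set $O\subset\RR^{2n}$ is a sequence $g=(g_k)$ of exact symplectic embeddings that converges to an open embedding $O\to\RR^{2n}$ in the following sense: each compact subset of $O$ is eventually in the domain of $g_k$, and convergence on it is uniform. The approximation is \emph{infinitesimal} if the limit is the inclusion.
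\end{defn}

Approximations can be restricted, composed and inverted.

\begin{prop}\label{prop.action}
To each infinitesimal approximation $\varphi$ on a connected open set one can assign $a(\varphi)\in\cR$, unchanged by restriction, such that:
\begin{enumerate}
\item[(i)] $a(\varphi\varphi')=a(\varphi)+a(\varphi')$;
\item[(ii)] $a(g\varphi g^{-1})=a(\varphi)$ for every approximation $g$;
\item[(iii)] if $\varphi_k$ is the identity with constant primitive $s_k$, then $a(\varphi)=(s_k)$.
\end{enumerate}
\end{prop}

\begin{proof}
For sequences of branes, write $K_k\approx K_k'$ if $c(K_k,K_k')+c(K_k',K_k)\to0$. In this case call $(c(K_k,K_k'))\in\cR$ their \emph{difference}. By (S2), $\approx$ is an equivalence relation and differences add. Moreover, if $K_k\approx K'_k$ and $L_k\approx L_k'$ with differences $\alpha$ and $\beta$, then
\begin{equation}\label{eqn.difference}
\big(c(K_k,L_k)-c(K_k',L_k')\big)=\alpha-\beta\quad\text{in }\cR .
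\end{equation}

Let $\varphi$ be infinitesimal on $O$, and let $f:D_r\to O$ be a symplectic immersion. Lemma~\ref{lemma.lift} gives symplectic embeddings $\varphi^f_k$, defined for large $k$ on any smaller disk bundle. We give them the primitives for which $f\varphi_k^f=\varphi_kf$ holds as exact maps. These do not depend on the primitive chosen for $f$. By (S4) we have $\varphi_k^fZ\approx Z$. Let $a_f(\varphi)$ be the difference.

{\bf Changing the test sphere.} Let $K_k$ be any branes in $D_{r'}$, where $r'<r$, such that $\varphi_k^fK_k\approx K_k$. Then this difference is also $a_f(\varphi)$. Indeed, (S3) gives $c(\varphi^f_kK_k,\varphi_k^fZ)=c(K_k,Z)$, and we apply \eqref{eqn.difference}.

For a symplectic embedding $\psi:D_s\to\inte D_r$, take $K_k=\psi Z$. Then (S3) shows that $a_{f\psi}(\varphi)=a_f(\varphi)$. If a Lagrangian immersion is $C^\infty$-close to $f|_Z$, any of its Weinstein neighborhoods has the form $f\psi$ after shrinking. So $a_f(\varphi)$ depends only on the regular Lagrangian homotopy class of $f|_Z$.

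We define $a(\varphi)=a_f(\varphi)$, where $f|_Z$ is the image of a Whitney sphere under a symplectic embedding of a round ball into $O$. Shrinking and linearizing the balls shows that all such immersions are regularly homotopic. Hence $a(\varphi)$ is well defined and unchanged by restriction.

{\bf The three properties.} Property (iii) is (S1). For (i), (S3) shows that $\varphi_k^f\varphi_k'^fZ\approx\varphi_k^fZ$ with difference $a(\varphi')$, and differences add.

For (ii), put $\varphi'=g\varphi g^{-1}$ and choose $f$ as in the definition of $a(\varphi)$. Fix a large $m$. Then $f'=g_mf$ can be used to compute $a(\varphi')$. Fix $s<r'<r$. If $m$ is large enough, the maps $\psi_k=(g_m^{-1}g_k)^f:D_s\to D_{r'}$ are defined for all $k\ge m$, converge uniformly, and satisfy $f'\psi_k=g_kf$. By uniqueness of lifts,
\[
(\varphi'_k)^{f'}\psi_k=\psi_k\,\varphi_k^f
\]
as exact maps near $Z$, for large $k$. By (S3), the branes $K_k=\psi_kZ$ therefore satisfy $(\varphi'_k)^{f'}K_k\approx K_k$ with difference $a(\varphi)$. We saw above that this difference equals $a(\varphi')$.
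\end{proof}

\subsection{Proofs of Theorem~\ref{thm.class} and Corollary~\ref{cor.TT}}

\begin{proof}[Proof of Theorem~\ref{thm.class}]
Choose a finite cover $\{V_\alpha\}$, with a chart for each member. Take it so fine that each nonempty $V_\alpha\cap V_\beta$ lies in a small open ball on which both charts are defined. On this ball choose an approximation $g_{\alpha\beta}$ of the transition map; primitives exist because the ball is simply connected. On triple intersections put
\[
a_{\alpha\beta\gamma}=a\big(g_{\alpha\beta}\,g_{\beta\gamma}\,g_{\alpha\gamma}^{-1}\big),
\]
a locally constant function with values in $\cR$. By (i) and (ii) this is a \v Cech cocycle. Replacing $g_{\alpha\beta}$ by $g'_{\alpha\beta}$ changes it by the coboundary of $a(g'_{\alpha\beta}g_{\alpha\beta}^{-1})$. The construction is compatible with refining the cover and enlarging the atlas. We thus obtain a class in
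\[
H^2(M;\cR)=\mathrm{Hom}(H_2(M;\ZZ),\cR)
\]
that depends only on the topological symplectic structure.

Let $(x_k)$ represent one of its periods. For any sequence of indices $\sigma(k)\to\infty$ we may replace each approximation $(g_k)$ by $(g_{\sigma(k)})$. This does not change the class, so $x_{\sigma(k)}-x_k\to0$. Hence $(x_k)$ is a Cauchy sequence, and the class lies in $H^2(M;\RR)$.

For a smooth atlas we may use constant approximations. By (iii) the cocycle is then the usual \v Cech representative of the class of the symplectic form, up to a universal sign which we absorb into the definition of $[\omega_M]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.TT}]
Theorem~\ref{thm.class} gives $h^*[\omega']=[\omega]$. So $h$ identifies the prequantum line bundles $L$, and hence the unit sphere bundles $E_p$ of $L^{\oplus(p+1)}$.

By~\cite[Theorem 1.1]{TT}, $\cF_p$ is equivalent to the algebra obtained from $\Omega(M)$ by adjoining an odd generator $\theta$ with $d\theta=\omega^{p+1}$. Up to quasi-isomorphism, this algebra depends only on the real homotopy type of $M$ together with the class $[\omega]$. Both are preserved by $h$.
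\end{proof}

\section{The fibration of tubes}\label{section.tubes}

From now on $M$ is a closed connected topological symplectic four-manifold, with an atlas as in Section~\ref{section.atlas}. We have $D_r\subset T^*S^2$, and cohomology has coefficients in $\FF_3$.

\subsection{Definition of tubes}

\begin{defn}
Let $V\subset M$ be a small open set. A \emph{tube} in $V$ is a pair $(D_r,f)$, where $r>0$ and $f:D_r\to V$, such that for some $j$ we have $f(D_r)\subset U_j$ and $\phi_jf$ is a smooth symplectic immersion. We then call the tube \emph{$j$-smooth}.

A morphism $(D_r,f)\to(D_s,f')$ is either an identity or a continuous injection
\[
u:D_r\to\inte D_s,\qquad f'u=f,
\]
that induces the identity on $H_2(\,\cdot\,;\ZZ)=\ZZ$. We write $\cC(V)$ for the resulting category, and $\cC_j(V)$ for the full subcategory of $j$-smooth tubes.
\end{defn}

A morphism is locally of the form $f'^{-1}f$. So it preserves orientation and volume, and it extends to an embedding of a neighborhood of $D_r$. In particular, non-identity morphisms strictly increase the radius. It follows that finitely many morphisms always generate a finite subcategory.

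Let $\cU$ be the poset of small open sets homeomorphic to $\RR^4$. These sets form a basis, so $\{V\in\cU:y\in V\}$ is cofiltered for each $y\in M$. By (H3) we have weak equivalences
\begin{equation}\label{eqn.base}
|\cU|\longleftarrow\hocolim_{V\in\cU}V\longrightarrow M .
\end{equation}
Let $\cT$ be the Grothendieck construction of $V\mapsto\cC(V)$. Its objects are pairs consisting of $V\in\cU$ and a tube in $V$. We write
\[
\rho:|\cT|\to|\cU|\simeq M
\]
for the projection. The goal of this section is the following.

\begin{theorem}\label{thm.injective}
If $H^2(M)=0$, then $\rho^*:H^4(M)\to H^4(|\cT|)$ is injective.
\end{theorem}

\subsection{Tubes in one chart}

For an open set $O\subset\RR^4$, let $\cS(O)$ be the category of smooth tubes in $O$. Its morphisms are automatically smooth and symplectic. If $V\subset U_i$, then $\cC_i(V)=\cS(\phi_iV)$. Put
\[
F=\Mon_{hSO(3)} .
\]

\begin{lemma}\label{lemma.smooth}
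For contractible $O$ there is a chain of weak equivalences $|\cS(O)|\simeq F$, natural for inclusions. Moreover, every symplectic embedding $g:O\to\RR^4$ induces the same map $H_*(|\cS(O)|)\to H_*(|\cS(\RR^4)|)$ as the inclusion.
\end{lemma}

\begin{proof}
Consider the diagram $(D_r,f)\mapsto\Emb(D_r)$ indexed by $\cS(O)$, and let $Y$ be its homotopy colimit. The maps
\[
\Emb(D_r)\to\Imm(O),\qquad \iota\mapsto f\iota,
\]
are compatible and $SO(3)$-equivariant. They are local homeomorphisms, because $f$ is a local symplectomorphism and embeddings form an open set.

We check the hypothesis of Lemma~\ref{lemma.etale}. Fix $\ell\in\Imm(O)$. The category to be considered consists of tubes $(D_r,f)$ with an embedding $\iota\in\Emb(D_r)$ such that $f\iota=\ell$. By Weinstein's theorem, $\ell$ extends to a symplectic immersion $w:D_\epsilon\to O$, so the category is nonempty. Given a finite subcategory, shrink $\epsilon$. Then for each of its objects, $w$ lifts through $f$ to an embedding $D_\epsilon\to\inte D_r$ extending $\iota$. These lifts are unique, so they commute with all morphisms. Every finite subcategory therefore has a cone, and the category is weakly contractible.

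Thus $Y\to\Imm(O)$ is a weak equivalence. Taking homotopy orbits gives
\[
|\cS(O)|\longleftarrow Y_{hSO(3)}\longrightarrow\Imm(O)_{hSO(3)}\longrightarrow F .
\]
The first arrow is a weak equivalence by \eqref{eqn.hind}, and the third by Theorem~\ref{thm.GL}.

The first two arrows are natural for symplectic embeddings of $O$. As for the third, $d(g\ell)=(Dg\circ\ell)\,d\ell$. The map $Dg:O\to Sp(4,\RR)$ is homotopic to the constant map with value the identity. This gives an equivariant homotopy between $\ell\mapsto d(g\ell)$ and $\ell\mapsto d\ell$, and proves the last assertion.
\end{proof}

\begin{lemma}\label{lemma.fiber}
The space $F$ is connected. The group $H^1(F)$ has a basis $a,b$, the group $H^2(F)$ is spanned by $ab$, and $H^3(F)=0$.
\end{lemma}

\begin{proof}
Lagrangian monomorphisms $\RR^2\to\RR^4$ form a space equivalent to $U(2)$, and $TS^2\otimes\mathbb C$ is trivial. Hence
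\[
\Mon\simeq\mathrm{Map}(S^2,U(2))\simeq S^1\times S^3\times\Omega^2S^3 .
\]
The first $3$-torsion in the homotopy of $S^3$ is in $\pi_6$. So in degrees at most three, $\Omega^2S^3$ has the mod $3$ cohomology of a circle. Also $BSO(3)$ has no mod $3$ cohomology in degrees $1,2,3$. Therefore $H^k(F)\to H^k(\Mon)$ is an isomorphism for $k\le2$, which proves all but the last assertion.

Let $F'=\Mon_{hSO(2)}$, where $SO(2)$ is the stabilizer of a pole. Then $F'\to F$ is an oriented $S^2$-bundle. Its vertical Euler class restricts to twice a generator, so Leray--Hirsch gives
\[
\dim H^3(F')=\dim H^3(F)+\dim H^1(F)=\dim H^3(F)+2 .
\]
On the other hand, evaluation at the pole gives a fibration
\[
\Omega^2S^3\longrightarrow F'\longrightarrow U(2)/SO(2)\cong S^1\times S^2 .
\]
In total degree three, its Serre spectral sequence has only the terms $E_2^{3,0}$ and $E_2^{2,1}$, and each has dimension at most one. Thus $\dim H^3(F')\le2$, and $H^3(F)=0$.
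\end{proof}

\subsection{Changing the chart}

The next lemma is the only place where we use the approximations of the transition maps.

\begin{lemma}\label{lemma.approx}
Let $V\in\cU$ and $V\subset U_i$. Then $|\cC_i(V)|\to|\cC(V)|$ is a weak equivalence. The resulting isomorphism
\[
H_*(|\cC(V)|)\cong H_*(|\cS(\phi_iV)|)\cong H_*(F)
\]
does not depend on $i$.
\end{lemma}

\begin{proof}
Let $\cA\subset\cC(V)$ be a finite subcategory. We will construct a functor $J:\cA\to\cC_i(V)$ and a natural transformation $\eta$ from $J$ to the inclusion of $\cA$. On $i$-smooth objects $\eta$ lies in $\cC_i(V)$, since this subcategory is full. Every compact subset of $|\cC(V)|$ lies in some $|\cA|$. It will follow that any map of a pair $(D^m,\partial D^m)$ to $(|\cC(V)|,|\cC_i(V)|)$ deforms, as a map of pairs, into $|\cC_i(V)|$.

Choose $\delta>0$ less than half of every radius occurring in $\cA$, and so small that each non-identity morphism $u:D_r\to D_s$ of $\cA$ has image in $D_{s-2\delta}$. For each object $(D_r,f)$, choose $j$ for which it is $j$-smooth. Since $V$ is small, there is a symplectic embedding $g:\phi_j(V\cap U_j)\to\RR^4$ as close to $\phi_i\phi_j^{-1}$ as we wish. Then $\gamma=\phi_i^{-1}g\phi_j$ is an injection, defined near $f(D_r)$ and close to the identity. Put
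\[
J(D_r,f)=(D_{r-\delta},\gamma f),\qquad \eta=\gamma^f:D_{r-\delta}\to\inte D_r .
\]
The tube $J(D_r,f)$ is $i$-smooth. By Lemma~\ref{lemma.lift}, $\eta$ is a morphism from it to $(D_r,f)$, and $\eta(\inte D_{r-\delta})\supset D_{r-2\delta}$.

For a non-identity morphism $u:(D_r,f)\to(D_s,f')$, define
\[
J(u)=\eta'^{-1}u\,\eta:D_{r-\delta}\to\inte D_{s-\delta}.
\]
This is defined by our choice of $\delta$. It is a morphism of tubes, since
\[
\gamma'f'J(u)=f'\eta'J(u)=f'u\eta=f\eta=\gamma f .
\]
By its form, $J$ respects composition and $\eta$ is natural. No relation between the maps $\gamma$ chosen for different objects is needed. This proves the first assertion.

For the second, suppose also $V\subset U_j$. A homology class of $|\cC(V)|$ is carried by a finite subcategory $\cA\subset\cC_j(V)$. Use a single $g$ for all objects of $\cA$. Then $\eta'u$ and $u\eta$ are lifts of $\gamma f$ through $f'$, both close to $u$, so they coincide. Hence $J(u)$ is the restriction of $u$. Read in the two charts, $J$ is therefore the functor that shrinks each tube by $\delta$ and then composes with $g$. Shrinking is homotopic to the inclusion of $\cA$. Composition with $g$ acts as the identity on $H_*(F)$, by Lemma~\ref{lemma.smooth}.
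\end{proof}

\subsection{Proof of Theorem~\ref{thm.injective}}

\begin{proof}
Let $V\subset V'$ be members of $\cU$, and choose $U_i\supset V'$. By Lemmas~\ref{lemma.smooth} and~\ref{lemma.approx}, the map $|\cC(V)|\to|\cC(V')|$ is a weak equivalence, and it respects the identifications of homology with $H_*(F)$. By (H1) and (H2), the map $\rho$ has homotopy fiber $F$, and its Serre spectral sequence has constant coefficients:
\[
E_2^{s,t}=H^s(M)\otimes H^t(F)\ \Longrightarrow\ H^{s+t}(|\cT|).
\]
The differentials that can hit $E^{4,0}$ start at $E_2^{2,1}$, $E_3^{1,2}$ and $E_4^{0,3}$. The first group is zero because $H^2(M)=0$, and the third is zero by Lemma~\ref{lemma.fiber}. The classes $a,b\in H^1(F)$ are permanent cycles, again because $H^2(M)=0$. So $E_2^{1,2}=H^1(M)\cdot ab$ consists of permanent cycles. Hence $H^4(M)=E_2^{4,0}$ survives.
\end{proof}

\section{The Euler class of the tangent sphere bundle}\label{section.euler}

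The symplectic charts orient $M$. Let
\[
U_M\in H^4(M\times M,\,M\times M-\Delta_M)
\]
be the Thom class of the diagonal. Its restriction $e\in H^4(M)$ to the diagonal is the Euler class of the tangent $S^3$-fibration, and $\langle e,[M]\rangle=\chi(M)$ mod $3$; see~\cite[\S11]{MS}.

\begin{theorem}\label{thm.vanish}
For every closed connected topological symplectic four-manifold, $\rho^*e=0$ in $H^4(|\cT|)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
If $H^2(M)=0$, then Theorems~\ref{thm.injective} and~\ref{thm.vanish} give $e=0$, so $3$ divides $\chi(M)$. The four-sphere has $H^2(S^4)=0$ and $\chi(S^4)=2$.
\end{proof}

The proof of Theorem~\ref{thm.vanish} is purely topological. We will compute the class of the diagonal in the tautological family of tubes, and apply the Steenrod operation $\cP^1$ to it. Recall that $\cP^1$ raises degree by four, satisfies $\cP^1(vw)=\cP^1(v)w+v\cP^1(w)$, and cubes classes of degree two.

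\begin{lemma}\label{lemma.wu}
$\cP^1U_M=0$.
\end{lemma}

\begin{proof}
By duality, $H^8(M\times M,M\times M-\Delta_M)\to H^8(M\times M)$ is an isomorphism. The operation $\cP^1$ vanishes on $H^0(M)$, and on the rest of $H^*(M)$ for degree reasons. By the K\"unneth and Cartan formulas it vanishes on $H^*(M\times M)$.
\end{proof}

\subsection{The tautological family}

A tube is covariant for morphisms, but its boundary is not. To deal with this we subdivide $\cT$. Let $\cD$ be the category whose objects are composable pairs $\xi_0\to\xi_1\to\xi_2$ in $\cT$. A morphism to $\xi_0'\to\xi_1'\to\xi_2'$ is a chain
\[
\xi_0\to\xi_0'\to\xi_1'\to\xi_1\to\xi_2\to\xi_2'
\]
from which the arrows of the two objects are recovered by composition. Thus $\cD$ is covariant in $\xi_0$ and $\xi_2$, and contravariant in $\xi_1$.

Forgetting $\xi_0$ is a fibration of categories whose fibers are the slices $\cT_{/\xi_1}$. Then forgetting $\xi_1$ is an opfibration whose fibers are $(\cT_{/\xi_2})^{\mathrm{op}}$. By (H2), passing to $\xi_2$ gives a weak equivalence
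\[
B:=|\cD|\longrightarrow|\cT| .
\]
The space $B$ is connected, since $M$ and $F$ are. Put $R=H^*(B)$, and regard $\rho^*e$ as an element of $R$.

For an object of $\cD$, let $A\subset A'\subset X$ be the domains of its three tubes, embedded in one another by the given morphisms. Let $f:X\to M$ be the immersion. Define the following homotopy colimits over $\cD$:
\begin{align*}
(W,\partial W)&=\hocolim\,(X,\;X-\inte A'),\\
W_0&=\hocolim\,\inte A,\\
(P,\partial P)&=\hocolim\,\inte A\times(X,\;X-\inte A').
\end{align*}
The inclusion $W_0\to W$ is a weak equivalence. There are two projections $\pi_1,\pi_2:P\to W$, and a diagonal embedding $\Delta:W_0\to P$ whose image misses $\partial P$. The immersions give a map $f:W\to M$. Each tube maps into the contractible set $V$ of the object $\xi_2$. So \eqref{eqn.base} shows that $f$ factors up to homotopy through $B$, and
\begin{equation}\label{eqn.frombase}
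f^*e\in H^4(W)\ \text{ is the pullback of }\ \rho^*e\in R .
\end{equation}

\begin{lemma}\label{lemma.LH}
There are classes $x\in H^2(W)$, $t\in H^2(W,\partial W)$, $p\in R^4$ and $\kappa\in R^2$ with the following properties. Write $x_i=\pi_i^*x$ and $t_2=\pi_2^*t$.
\begin{enumerate}
\item[(i)] $H^*(W)$ is free over $R$ on $1,x$, and $x^2=p$.
\item[(ii)] The image of $t$ in $H^2(W)$ is $y=-2x+\kappa$, and $xt$ restricts to the orientation class of each fiber $(X,X-\inte A')$.
\item[(iii)] $H^*(P,\partial P)$ is free over $R$ on $t_2,\ x_1t_2,\ x_2t_2,\ x_1x_2t_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cohomology of $X\simeq S^2$ has basis $1,g$, where $g$ is dual to the zero section. Excision and duality give
\[
H^k(X,X-\inte A')\cong H^k(A',\partial A')\cong H_{4-k}(A').
\]
So the relative cohomology has basis $\tau,g\tau$, where $\tau$ is Poincar\'e dual to the zero section and $g\tau$ is the orientation class. The zero section has self-intersection $-2$, so $\tau$ maps to $-2g$ in $H^2(X)$. Morphisms of tubes preserve the orientation and the class of the zero section. They therefore preserve $g$ and $\tau$, and all coefficient systems are constant.

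In the spectral sequence of $W\to B$ we have $0=d_3(g^2)=2(d_3g)g$, so $d_3g=0$. Thus $g$ extends to a class $x$. Completing the square, we may assume $x^2\in R$. The class $\tau$ lies in the lowest nonzero row of the spectral sequence of $(W,\partial W)$, so it extends to a class $t$. The assertions now follow from Leray--Hirsch.
\end{proof}

\subsection{The class of the diagonal}

\begin{lemma}\label{lemma.diagonal}
There is a class $U\in H^4(P,\partial P)$ such that:
\begin{enumerate}
\item[(i)] $U$ restricts to the orientation class on each $\{v\}\times(X,X-\inte A')$;
\item[(ii)] $\Delta^*U=f^*e$ in $H^4(W_0)$;
\item[(iii)] $\cP^1U=0$;
\item[(iv)] $(x_1-x_2)\,U=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each object of $\cD$, let
\[
N=(\inte A\times X)-\{(v,w): v\ne w,\ f(v)=f(w)\}.
\]
Since $f$ is locally injective, $N$ is an open neighborhood of the diagonal. It is functorial in the object. The map $f\times f$ sends the pair $(N,N-\Delta)$ to $(M\times M,M\times M-\Delta_M)$. Pull $U_M$ back to the homotopy colimit of these pairs. Excision holds objectwise, and hence for the homotopy colimits. So we obtain a class
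\[
\widetilde U\in H^4(P,\,P-\Delta W_0).
\]
Let $U$ be its restriction to $(P,\partial P)$. Property (i) holds because $f$ is an orientation-preserving local homeomorphism. Property (ii) holds by construction, and (iii) follows from Lemma~\ref{lemma.wu}.

The class $x_1-x_2$ vanishes on $\Delta W_0$. The inclusion $\Delta W_0\subset P$ is a closed cofibration, since it is one objectwise. So $x_1-x_2$ vanishes on an open neighborhood $Q$ of $\Delta W_0$. The product $(x_1-x_2)\widetilde U$ then comes from
\[
H^6\big(P,\;Q\cup(P-\Delta W_0)\big)=H^6(P,P)=0 .
\]
This proves (iv).
\end{proof}

\subsection{Proof of Theorem~\ref{thm.vanish}}

\begin{proof}
We first determine $U$. By Lemma~\ref{lemma.LH}(iii) and Lemma~\ref{lemma.diagonal}(i),
\[
U=(\alpha x_1+x_2+z)\,t_2\qquad\text{for some }\alpha\in\FF_3,\ z\in R^2 .
\]
Since $x_1^2=x_2^2=p$, Lemma~\ref{lemma.diagonal}(iv) reads
\[
\big[(\alpha-1)(p-x_1x_2)+z(x_1-x_2)\big]\,t_2=0 .
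\]
Hence $\alpha=1$ and $z=0$, that is,
\begin{equation}\label{eqn.U}
U=(x_1+x_2)\,t_2 .
\end{equation}

{\bf The Euler class.} Restricting \eqref{eqn.U} to the diagonal gives
\[
f^*e=2xy=-4p+2\kappa x
\]
in $H^*(W_0)=H^*(W)$. By \eqref{eqn.frombase} the left side lies in $R$. So Lemma~\ref{lemma.LH}(i) yields
\begin{equation}\label{eqn.e}
\kappa=0,\qquad \rho^*e=-4p .
\end{equation}

{\bf The Steenrod operation.} We have $\cP^1x=x^3=px$. Since $y=-2x$, we also have $\cP^1t=t^3=y^2t=4pt$. Applying the Cartan formula to \eqref{eqn.U} gives
\[
\cP^1U=5p\,(x_1+x_2)\,t_2 .
\]
The left side is zero by Lemma~\ref{lemma.diagonal}(iii). The classes $x_1t_2$ and $x_2t_2$ belong to a basis over $R$, and $5$ is invertible in $\FF_3$. Therefore $p=0$, and \eqref{eqn.e} gives $\rho^*e=0$.
\end{proof}

\begin{remark}
For a smooth symplectic form, Theorem~\ref{thm.vanish} reflects the identity $c_1^2=2\chi+3\sigma$. The Maslov class of $F$ transgresses to $c_1$, so $c_1$ vanishes on $|\cT|$, and mod $3$ the Euler class must vanish there as well. The argument above recovers this consequence of an almost complex structure without having one.
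\end{remark}

\subsection{Looking forward}

Our results leave two questions open. The first concerns $S^{2n}$ for $n\ge3$. Lemma~\ref{lemma.approx} adapts to every dimension, but the computation of the fiber rests on Theorem~\ref{thm.hind}, for which we have no higher-dimensional substitute.

The second is whether the class of Theorem~\ref{thm.class} satisfies $\langle[\omega_M]^n,[M]\rangle=n!\,\mathrm{vol}(M)$, where the volume is Lebesgue measure in the charts. In the language of~\cite{TT}, this would say that the Euler class of the last nontrivial sphere bundle $E_{n-1}$ still measures volume. It would exclude every sphere of dimension greater than two.

\end{document}
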